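\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{propo}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\ga}{\alpha}
\newcommand{\gd}{\delta}
\newcommand{\gL}{\Lambda}
\newcommand{\gU}{\Upsilon}

\begin{document}
\title{Irrationally indifferent attractors of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational map of degree at least two with an irrationally indifferent fixed point. We prove that $f$ has a critical point whose orbit closure is a Jordan curve, a one-sided hairy Jordan curve, or a Cantor bouquet, according as the rotation number is of Herman type, of Brjuno but not Herman type, or not of Brjuno type. We also describe the closed invariant subsets of this set. This confirms a conjecture of Cheraghi. In particular, the Brjuno condition is optimal for all rational maps, and all their Siegel disks are Jordan domains.
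\end{abstract}
\maketitle

\section{Introduction}

\subsection{Irrationally indifferent attractors}
Throughout, $f$ is a rational map of degree $d\ge2$ with
\begin{equation}\label{E:f}
f(0)=0,\qquad f'(0)=e^{2\pi i\ga},\qquad \ga\in(0,1)\setminus\mathbb Q .
\end{equation}
If $f$ is conformally conjugate to a rotation near $0$, the largest domain on which this holds is the \textbf{Siegel disk} $\Delta(f)$. Otherwise we put $\Delta(f)=\emptyset$. Siegel and Brjuno \cite{Sie,Brj} showed that $\Delta(f)\ne\emptyset$ when $\ga$ is a Brjuno number, and Yoccoz \cite{Y95} proved the converse for quadratic polynomials. Write
\[\gL(z)=\overline{\{f^j(z): j\ge1\}}.\]
By a theorem of Ma\~n\'e \cite{Man}, there is a recurrent critical point $c$ such that $\gL(c)$ contains $\partial\Delta(f)$, or contains $0$ if there is no Siegel disk. We ask what this set looks like. For general germs there is no tame answer: the invariant continua of P\'erez-Marco \cite{PM} always exist, but even the boundary of a Siegel disk can be a pseudo-circle \cite{Ch}.

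For $\ga$ of bounded type, the surgery of Douady and Ghys \cite{Dou} was extended by Zakeri, Shishikura and finally Zhang \cite{Zha}, who proved that $\partial\Delta(f)$ is a quasicircle through a critical point for every rational $f$. Petersen and Zakeri \cite{PZ} treated almost every $\ga$ in the quadratic family.

Cheraghi \cite{C17} found the full picture for $\ga$ of sufficiently high type and $f$ in the class of Inou and Shishikura \cite{IS}. There $\gL(c)$ has one of three topologies, selected by the arithmetic of $\ga$. Shishikura and Yang \cite{SY} independently described the boundary of the Siegel disk in that setting. Cheraghi conjectured that the trichotomy, and his description of the dynamics on $\gL(c)$, hold for all rational maps and all $\ga$ \cite{C17,C23}.

Later progress has come from the pseudo-Siegel bounds of Dudko and Lyubich \cite{DL}. They have led to the trichotomy for all neutral quadratic polynomials; see \cite{Lim} and the related paper \cite{DLL}. Dudko, Luo and Zhang \cite{DLZ} extended the bounds to polynomials of Zakeri type. Using a reduction of Buff, Ch\'eritat and Roesch \cite{BCR}, they deduced that the Brjuno condition is optimal for all polynomials. They state the trichotomy for polynomials, and the optimality for rational maps, as conjectures.

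\subsection{Statements of the results}
We prove Cheraghi's conjecture. The arithmetic and topological terms are defined in Section~\ref{S:arith}.

\begin{main}[trichotomy for rational maps]\label{T:A}
Every rational map $f$ of degree at least two satisfying \eqref{E:f} has a critical point $c_f$ for which one of the following holds:
\begin{itemize}
\item[(i)] $\ga$ is a Herman number, and $\gL(c_f)=\partial\Delta(f)$ is a Jordan curve;
\item[(ii)] $\ga$ is a Brjuno number but not a Herman number, and $\gL(c_f)$ is a one-sided hairy Jordan curve with base $\partial\Delta(f)$;
\item[(iii)] $\ga$ is not a Brjuno number, and $\gL(c_f)$ is a Cantor bouquet at $0$.
\end{itemize}
\end{main}

\begin{main}[the chain of invariant sets]\label{T:B}
The non-empty closed invariant subsets of $\gL(c_f)$ are totally ordered by inclusion. The smallest is $\partial\Delta(f)$ if $\ga$ is a Brjuno number, and $\{0\}$ otherwise. In cases (ii) and (iii) they form an arc in the Hausdorff metric, and all but the smallest are one-sided hairy Jordan curves and Cantor bouquets, respectively.
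\end{main}

\begin{main}[dynamics on the attractor]\label{T:C}
The map $f:\gL(c_f)\to\gL(c_f)$ is a homeomorphism, and $f^{q_n}\to\mathrm{id}$ uniformly on $\gL(c_f)$, where $p_n/q_n$ are the convergents of $\ga$. Every non-empty closed invariant subset equals $\gL(z)$ for some $z\in\gL(c_f)$.
\end{main}

The next statement settles conjectures going back to Douady \cite{Dou} and Herman \cite{H85}. Periodic points are covered by passing to an iterate.

\begin{maincor}\label{T:D}
For every rational map of degree at least two satisfying \eqref{E:f}, $\Delta(f)\neq\emptyset$ if and only if $\ga$ is a Brjuno number. In that case $\Delta(f)$ is a Jordan domain, and $\partial\Delta(f)$ contains a critical point if and only if $\ga$ is a Herman number.
\end{maincor}

We use inverse branches of $f$ on the whole sphere, so the non-rational members of the Inou--Shishikura class are not covered. We also do not claim a conjugacy to the model map of \cite{C23}.

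\subsection{Methodology}
We use neither the bounds of \cite{IS} nor those of \cite{DL,DLZ}. For each $n$ we take a largest disk on which the first $q_n$ iterates of $f$ are close to rotations. Almost invariant disks are also the central object of \cite{DL}, but ours are defined by an extremal property. Finiteness of the degree enters through the fact that $f^{q_n}$ has $O(q_n)$ critical values, and this fact is used twice.

In Section~\ref{S:charts}, a count in the spirit of Benjamini and Schramm \cite{BS} finds a place on the edge of the disk where the critical values are sparse. If they caused no branching there, the iterates would be nearly affine and the disk could be enlarged. A similar principle underlies the work of Graczyk and \'Swi\k{a}tek \cite{GS} on bounded type. It follows that a critical point lies near the disk, and that $f^{q_n}$ is not close to the identity. In Section~\ref{S:change} we deduce that the changes of coordinates between consecutive disks behave coarsely like those of Cheraghi's model.

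In Section~\ref{S:fences} we show that deeper disks stick out very little from a given one. The complement of the critical values has hyperbolic area $O(q_n)$, and a length--area argument turns an enclosing curve of length $K$ at a deep level into one of length $O(\sqrt K)$ at a shallower level. The disjointness needed here comes from the fact that rotated chords must cross, which is also exploited in \cite{DL}. In Section~\ref{S:top} we order each hair by speed, as in \cite{RRRS}, and finish the proofs.

\section{Arithmetic classes and hairy sets}\label{S:arith}

\subsection{Brjuno and Herman numbers}
Let $\ga_0=\ga$, let $\ga_{n+1}$ be the fractional part of $1/\ga_n$, and put
\[\gd_n=\ga_0\cdots\ga_{n-1}=|q_{n-1}\ga-p_{n-1}|.\]
We have $1/2<q_n\gd_n<1$ and $q_n\ga-p_n=-\ga_n(q_{n-1}\ga-p_{n-1})$. The points $j\ga$, $0\le j<q_n$, cut $\mathbb R/\mathbb Z$ into arcs with lengths in $[\gd_n,2\gd_n)$. Since $\ga_n\ga_{n+1}<1/2$,
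\begin{equation}\label{E:contr}
(\ga_n+0.01)(\ga_{n+1}+0.01)<0.53 .
\end{equation}

Let $B_n=\sum_{k\ge n}(\gd_k/\gd_n)\log(1/\ga_k)$. Then $\ga$ is a \textbf{Brjuno number} if $B_0<\infty$. Put $h_n(y)=e^y$ for $y\le\log(1/\ga_n)$, and $h_n(y)=(y-\log(1/\ga_n)+1)/\ga_n$ otherwise. Note that $h_n(y)\ge y+1$. Following Yoccoz \cite{Y02}, $\ga$ is a \textbf{Herman number} if for every $n$ there is $m\ge n$ with
\[h_{m-1}\circ\dots\circ h_n(0)\ge B_m .\]
With $L_n(y)=\log\min\{\max\{y,1\},1/\ga_n\}$, we have for $y\ge1$
\begin{equation}\label{E:h}
\ga_ny+L_n(y)-1\le h_n^{-1}(y)\le\ga_ny+L_n(y).
\end{equation}
The next lemma shows that the coefficient of $L_n$ is unimportant.

\begin{lem}\label{L:rec}
Let $a\ge1$. Suppose that non-negative numbers $s_i,t_i$, $n\le i\le m$, satisfy $s_m\le a(t_m+1)$ and, for $n\le i<m$,
\[s_i\le\ga_is_{i+1}+aL_i(s_{i+1})+a,\qquad t_i\ge\ga_it_{i+1}+a^{-1}L_i(t_{i+1})-a .\]
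Then $s_n\le C(t_n+1)$, where $C$ depends only on $a$.
\end{lem}

\begin{proof}
Let $b=100a^2$ and $u_i=\max\{0,s_i/b-t_i\}$. Then $u_m\le1$ and $L_i(s_{i+1})\le L_i(t_{i+1})+\log b+u_{i+1}$. Inserting this in the two hypotheses gives $u_i\le(\ga_i+0.01)u_{i+1}+a+1$. By \eqref{E:contr} the $u_i$ are bounded.
\end{proof}

\subsection{Cantor bouquets and hairy Jordan curves}\label{SS:hairy}
Consider functions $R:\mathbb R/\mathbb Z\to[0,1]$ such that
\begin{itemize}
\item[(a)] the sets $\{R=0\}$ and $\{R>0\}$ are both dense;
\item[(b)] at every $x$, the upper limits of $R$ from the left and from the right equal $R(x)$.
\end{itemize}
As in \cite{C17}, a \textbf{Cantor bouquet} is the image of $\{re^{2\pi ix}:0\le r\le R(x)\}$ under a homeomorphism of the plane. A \textbf{one-sided hairy Jordan curve} is such an image of the \textbf{straight hairy circle} $\{re^{2\pi ix}:1\le r\le1+R(x)\}$, and its base is the image of the unit circle.

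\section{Maximal almost linearising charts}\label{S:charts}

After a M\"obius conjugacy we assume that $f(\infty)=0$, and we fix $z_\infty$ with $f(z_\infty)=\infty$. The letters $C$ and $c$ denote positive constants depending only on $f$, which may change from line to line. All statements concern large $n$, and $o(1)$ refers to $n\to\infty$, uniformly in the other variables. Koebe's theorems are often used without comment.

A set is \textbf{small} if its spherical diameter is $o(1)$. The \textbf{hull} of a small continuum is its union with its small complementary components. By the maximum principle, $f$ maps the hull of $X$ into the hull of $f(X)$. If two hulls meet, then either the continua meet or one lies in the hull of the other.

\subsection{Charts}
Write $q=q_n$ and $\gd=\gd_n$. An \textbf{$n$-chart with base $y$} is a map $\Phi(w)=\varphi(e^{2\pi iw})$, defined for $\Im w>y$, with the following properties. The map $\varphi$ is univalent with values in $\C$, $\varphi(0)=0$ and $\varphi'(0)=1$. For $\Im w>y+\gd$,
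\begin{equation}\label{E:chart}
f(\Phi(w))=\Phi(w+\ga+e(w)),\qquad|e(w)|\le10^{-4}\gd^2e^{-(\Im w-y)/\gd},
\end{equation}
where $e$ is holomorphic and $1$-periodic.

We use the rescaled chart $\Psi(W)=\Phi(iy+\gd W)$. The variable $W$ is taken modulo $1/\gd$, and $\Im W$ is called its \textbf{height}. Above height $1$, $\Psi$ omits $0$, $\infty$ and $z_\infty$. Iterating \eqref{E:chart}, for $0\le j\le10q$ and $\Im W>2$ we get
\begin{equation}\label{E:T}
f^j\circ\Psi=\Psi\circ T_j,\qquad|T_j(W)-W-j\ga/\gd|\le e^{-\Im W}/500 .
\end{equation}
In particular these $f^j$ are univalent on $\Psi(\{\Im W>3\})\cup\{0\}$.

Put $G=f^{q_{n-1}}$ and $F=f^{q_n}$. In the chart, $G$ is close to a translation by $\pm1$, and $F$ has \textbf{displacement}
\[D(W)=T_q(W)-W-p_n/\gd=\mp\ga_n+O(e^{-\Im W}).\]
For $z=\Psi(W)$ with $\Im W\ge3$, we have $|G(z)-z|\asymp|\Psi'(W)|$ and
\begin{equation}\label{E:GF}
\begin{aligned}
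G(z)-z&=\pm\Psi'(W)\,\big(1+O(\gd+1/\Im W)\big),\\
F(z)-z&=D(W)\Psi'(W)\,\big(1+O(\gd+1/\Im W)\big).
\end{aligned}
\end{equation}

Truncating the formal linearising series gives $n$-charts with large base. The base is bounded below, because $f$ is not injective on large disks. By compactness there is an $n$-chart $\Phi_n$ with least base $y_n$. We denote its rescaling by $\Psi_n$ and its displacement by $D_n$. An $(n+1)$-chart is an $n$-chart, so $y_n$ is non-decreasing.

\begin{lem}\label{L:small}
We have $\sup_{\Im W\ge3}|\Psi_n'|/(1+|\Psi_n|^2)=o(1)$.
\end{lem}

\begin{proof}
Otherwise, by Montel's theorem, a sequence of maps $\zeta\mapsto\Psi_n(W_n+\zeta)$ with $\Im W_n\ge3$ converges on $|\zeta|<3/2$ to a univalent map. So a fixed disk $U$ lies in $\Psi_n(\D(W_n,1/10))$ for all these large $n$. By \eqref{E:T}, the sets $f^j(U)$, $j\ge0$, are pairwise disjoint. On the other hand $|D_n|<1.01$, so along a subsequence the maps $f^{q_n}$ converge on $U$ to a univalent map. Then the sets $f^{q_n}(U)$ meet, a contradiction.
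\end{proof}

\begin{lem}\label{L:compare}
Let $\Phi$ and $\tilde\Phi$ be $n$-charts, and let $y$ be the larger of their bases. Then $\chi=\Phi^{-1}\circ\tilde\Phi$ is defined for $\Im w\ge y+C\gd$, and there
\[|\chi(w)-w|/\gd+|\chi'(w)-1|\le Ce^{-(\Im w-y)/\gd}.\]
\end{lem}

\begin{proof}
Near $i\infty$ write $\chi=\mathrm{id}+u$, with $u$ periodic and $u(i\infty)=0$. By \eqref{E:chart}, $u(w+\ga)-u(w)=O(e^{-\Im w/\gd})$. Hence $u$ has no Fourier modes $k$ with $2\pi k<1/\gd$.

Fix a large constant $C_1$. Let $y'\ge y+C_1\gd$ be least such that $\tilde\Phi(\{\Im w>y'\})\subset\Phi(\{\Im w>y+C_1\gd\})$. The first formula of \eqref{E:GF}, applied in both charts, gives $|u'|\le1$ on $\Im w>y'$. By the Schwarz lemma and integration, $|u'|$ and $|u|/\gd$ are at most $e^{-(\Im w-y')/\gd}$. So $\Im\chi\ge y'-\gd$ on this half-plane, and minimality forces $y'\le y+(C_1+1)\gd$.
\end{proof}

\subsection{Enlarging a chart}

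\begin{lem}\label{L:extend}
There is $R_0$ such that for every large $n$ there are $W_0$ of height $5$ and $j\le q_n$ for which $f^j$ is not a univalent map from $\D(\Psi_n(W_0),R_0|\Psi_n'(W_0)|)$ into $\C$.
\end{lem}

\begin{proof}
We drop the index $n$ from $\Phi_n$, $\Psi_n$ and $y_n$. Suppose that the lemma fails. Then along a subsequence there are $R_n\to\infty$ such that all $f^j$, $j\le q$, are univalent into $\C$ on $\D(z_0,R_nr)$. Here $W_0$ is any point of height $5$, $z_0=\Psi(W_0)$ and $r=|\Psi'(W_0)|$. Call $\D(z_0,Rr)$, with $R$ independent of $n$, a \emph{test disk}. We construct an $n$-chart with base $y-7\gd$, which is a contradiction.

\emph{Step 1: $F$ and $G$ are nearly translations.}
On a test disk each $(f^j)'$ is constant up to a factor $1+o(1)$. At $\Psi(W_0+it)$, both $F'$ and $G'$ are $1+O(\gd+1/t)$ by \eqref{E:T}. As $t$ is arbitrary, $F'$ and $G'$ are $1+o(1)$ on test disks. Now evaluate \eqref{E:GF} at $W_0+it$, again with $t$ arbitrary. With $\kappa=G(z_0)-z_0$ we find, on test disks,
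\[G(z)-z=\kappa+o(r),\qquad F(z)-z=-\ga_n\kappa+o(r),\qquad|\kappa|\asymp r .\]

\emph{Step 2: averaging.}
Let $s=q_{n-1}\ga-p_{n-1}=\pm\gd$, and put
\[\omega=\frac{e^{2\pi is}-1}{2\pi i}\,\frac{dz}{G(z)-z},\qquad\bar\omega=\frac1q\sum_{j=0}^{q-1}(f^j)^*\omega .\]
Since $f^j$ commutes with $G$ and is nearly affine, $(f^j)^*\omega=(1+o(1))\omega$ on test disks. So on test disks
\begin{equation}\label{E:omega}
\bar\omega=(1+o(1))\,\frac{s\,dz}{\kappa},\qquad\int_z^{F(z)}\omega=q\ga-p_n+o(\gd).
\end{equation}

The residue of $\omega$ at $0$ is $1/(2\pi i)$. Hence on $\Im w>y+3\gd$ the form $\Phi^*\omega$ has a primitive $\xi$ such that $\xi(w)-w$ is periodic and vanishes at $i\infty$. Its derivative is bounded, since $|G(z)-z|\asymp|\Psi'(W)|$. Let $T(w)=w+\ga+e(w)$. Then $\bar\xi=q^{-1}\sum_{j<q}(\xi\circ T^j-j\ga)$ is a primitive of $\Phi^*\bar\omega$, and with $z=\Phi(w)$,
\begin{equation}\label{E:error}
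\bar\xi(T(w))-\bar\xi(w)-\ga=\frac1q\Big(\int_z^{F(z)}\omega-(q\ga-p_n)\Big).
\end{equation}
On horizontal lines, $\xi(w)-w$ has mean zero and bounded variation over a period. By the Denjoy--Koksma inequality and \eqref{E:T}, $\bar\xi(w)-w=O(\gd)$ on the line $\Im w=y+5\gd$, and hence above it. So for some constant $C_1$, the map $\tilde\Phi=\Phi\circ\bar\xi^{-1}$ is defined and univalent modulo $1$ on $\Im w\ge y+C_1\gd$. It is normalised at $i\infty$ as a chart is.

Each point of the line $\Im w=y+C_1\gd$ is mapped by $\tilde\Phi$ into a test disk. By \eqref{E:omega}, the primitives of $\bar\omega$ are nearly affine on test disks. Their inverses continue $\tilde\Phi$ to the disks of radius $(C_1+11)\gd$ centred on that line. Thus $\tilde\Phi$ is holomorphic on $\Im w>y-11\gd$, and in the added strip
\begin{equation}\label{E:dir}
\tilde\Phi'(w)=(1+o(1))\,(G(z)-z)/s\neq0,\qquad z=\tilde\Phi(w).
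\end{equation}
Analytic continuation of \eqref{E:error}, together with \eqref{E:omega} and the maximum principle, gives
\[f(\tilde\Phi(w))=\tilde\Phi(w+\ga+\tilde e(w))\quad\text{on }\Im w>y-10\gd,\qquad\tilde e=o(\gd^2),\quad\tilde e(i\infty)=0 .\]

\emph{Step 3: univalence.}
Suppose that $\tilde\Phi$, regarded as a map of a disk, is not injective on $\Im w>y-10\gd$. Take the largest half-plane on which it is injective. By local univalence, two distinct points $w_1,w_2$ on its boundary have the same image. The two arcs of the image curve touch there with opposite orientations, so $\tilde\Phi'(w_1)/\tilde\Phi'(w_2)<0$. This contradicts \eqref{E:dir}.

\emph{Step 4: decay of the error.}
Consider bounded periodic holomorphic functions on $\Im w>y-9\gd$ which vanish at $i\infty$, with the supremum norm. Let $\Pi$ be a de la Vall\'ee Poussin mean which keeps the modes $k\le q/2$ and kills the modes $k\ge q$. Its norm is bounded. The equation $u(w+\ga)-u(w)=\Pi g$ has a solution $u=\mathcal Sg$ with
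\[\|\mathcal Sg\|\le C\|g\|\Big(\sum_{0<k<q}|e^{2\pi ik\ga}-1|^{-2}\Big)^{1/2}\le C\|g\|/\gd ,\]
by the Cauchy--Schwarz and Parseval relations. Hence $u\mapsto\mathcal S(\tilde e\circ(\mathrm{id}+u))$ is a contraction of the ball $\|u\|\le\gd/10$, and its fixed point has norm $o(\gd)$. For $\psi=\mathrm{id}+u$ we get
\[\psi(w)+\ga+\tilde e(\psi(w))-\psi(w+\ga)=(1-\Pi)(\tilde e\circ\psi)(w).\]
The right side is $o(\gd^2)$ and has only modes $k>q/2$. Since $\pi q\gd>1$, it is at most $o(\gd^2)e^{-(\Im w-y+9\gd)/\gd}$. Also $\psi'=1+o(1)$ on $\Im w>y-8\gd$. Therefore $\tilde\Phi\circ\psi$ is an $n$-chart with base $y-7\gd$.
\end{proof}

\subsection{A critical point near the chart}

\begin{propo}\label{P:bounds}
For every large $n$:
\begin{itemize}
\item[(i)] $\sup_{\Im W\ge3}|D_n(W)|\ge c$;
\item[(ii)] there are a critical point $\mathfrak c$ of $f$ and $W$ with $4\le\Im W\le6$ such that $|\mathfrak c-\Psi_n(W)|\le C|\Psi_n'(W)|$, and the spherical distance from $\mathfrak c$ to $\Psi_n(W)$ is $o(1)$.
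\end{itemize}
\end{propo}

\begin{proof}
Fix $R$ much larger than $R_0$. Let $S$ be the set of finite critical values of $f^{2q}$, so $|S|\le4dq$. For $0\le k<q$ let $z_k=\Psi_n(k+5i)$ and $r_k=|\Psi_n'(k+5i)|$. The disks $\D(z_k,r_k/8)$ are pairwise disjoint.

\emph{Step 1: a place where $S$ is sparse.}
Fix an integer $\ell$. For a dyadic square $Q$ meeting $S$, let $\nu(Q)$ count its dyadic subsquares $\ell$ generations down which meet $S$. Let $N_i$ be the number of dyadic squares of side $2^{-i}$ meeting $S$. Then
\[\sum_Q(\nu(Q)-1)=\sum_{i\in\mathbb Z}(N_{i+\ell}-N_i)\le\ell|S| .\]
Cover each $\D(z_k,3Rr_k)$ by four dyadic squares with side in $[6Rr_k,12Rr_k)$. By disjointness, a given square is used for at most $CR^2$ indices $k$. So for at least half of the indices, $S\cap\D(z_k,3Rr_k)$ is covered by $CR^2\ell$ squares of side at most $12R2^{-\ell}r_k$. We fix $\ell$ so large that these sides add up to less than $r_k/1000$.

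By the growth theorem, the $z_k$ lie in $O(\log q)$ dyadic annuli about $0$. By disjointness, each annulus contains at most $CR^2$ points $z_k$ with $|z_k|\le10Rr_k$. So we can choose $k$ as above with $|z_k|>10Rr_k$. Write $r=r_k$.

There are then a circle $\gamma$ about $z_k$ with radius in $[Rr,2Rr]$, and a segment from a point of $\D(z_k,r/100)$ to $\gamma$, both at distance at least $\eta r$ from $S$. Here $\eta>0$ is independent of $n$. Let $U$ be the disk bounded by $\gamma$.

\emph{Step 2: pulling back.}
For $j\le2q$ let $W_j=T_j^{-1}(k+5i)$, and let $g_j$ be the branch of $f^{-j}$ taking $z_k$ to $\Psi_n(W_j)$. Continue $g_j$ along the segment and then at most $d$ times around $\gamma$. This uses a bounded chain of disks of radius $\eta r$, on each of which $g_j$ is univalent and omits $0$, $\infty$ and $z_\infty$. By Koebe's theorem the lifted path has diameter at most $C|\Psi_n'(W_j)|$. By Montel's theorem and Lemma~\ref{L:small}, it is small.

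Let $U_j$ be the component of $f^{-j}(U)$ containing $\Psi_n(W_j)$. It omits $0$ and $\infty$. Suppose that $f^{2q}:U_{2q}\to U$ is conformal. For $i<q$ the domain $U_{2q-i}$ contains the disk of radius $R|\Psi_n'(W_{2q-i})|/5$ about $\Psi_n(W_{2q-i})$, and all $f^j$, $j\le q$, are univalent into $\C$ on it. Every point of height $5$ is within distance $3$ of one of these $W_{2q-i}$. For large $R$ this contradicts Lemma~\ref{L:extend}.

So there is a least $i\le2q$ for which $f^i:U_i\to U$ is not conformal. The Jordan domain $U_{i-1}$ has small boundary and omits both $0$ and $\infty$, so it is small. Hence $U_i$ is a small Jordan domain containing a critical point. Its boundary covers $\gamma$ at least twice and at most $d$ times. The diameter bound above gives (ii).

\emph{Step 3: proof of (i).}
By Step 2, $g_i$ does not return to itself after one turn around $\gamma$. Neither does $g_{2q}$, because $g_i=f^{2q-i}\circ g_{2q}$. Suppose that $\sup_{\Im W\ge3}|D_n|\to0$ along a subsequence. Then $g_{2q}(z)-z=o(r)$ near $z_k$. By normality and the identity theorem, the same holds along the whole chain of disks. So the branches before and after one turn have overlapping images. Being inverse branches of the same map, they coincide. This is a contradiction.
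\end{proof}

\section{The changes of coordinates}\label{S:change}

\subsection{The displacement}
Write $D=D_n$ and $M(t)=\sup_{\Im W\ge t}|D(W)|$, so that $M(\infty)=\ga_n$. Since $T_j$ commutes with $T_q$, for $0\le j\le q$ and $\Im W\ge5$ we have
\begin{equation}\label{E:Dinv}
D(T_jW)=D(W)\big(1+O(e^{-\Im W})\big),
\end{equation}
and the last factor is within $1/10$ of $1$.

\begin{lem}\label{L:D}
\begin{itemize}
\item[(i)] For $t\ge3$, $M(t+1)\ge cM(t)$ and $M(t)\ge ce^{-Ct}$.
\item[(ii)] Let $\Im W=t\ge10$. On any continuum of diameter at least $1$ in $\overline\D(W,1)$, $\sup|D|\ge cM(t)$. If $D$ has no zero in $\D(W,5)$, then $|D(W)|\asymp M(t)$ and $|D'(W)/D(W)|\le C$.
\item[(iii)] The heights of the zeros of $D$ above height $12$ are covered by at most $C$ unit intervals.
\end{itemize}
\end{lem}

\begin{proof}
By the three lines theorem $\log M$ is convex. Also $M(2)\le2$, and $M(3)\ge c$ by Proposition~\ref{P:bounds}. This gives (i).

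On $\D(W,5)$ we have $|D|\le CM(t)$ by (i). By \eqref{E:Dinv}, $|D|\ge M(t)/2$ somewhere in $\D(W,3)$. So the functions $D(W+\cdot)/M(t)$ form a normal family on $\D(0,5)$, and no limit vanishes identically. This gives (ii).

It also shows that the mean of $\log|D|$ at height $11$ is at least $-C$. By Jensen's formula, $D$ has at most $Cq$ zeros per period above height $11$. A zero $W$ above height $12$ gives $q$ distinct zeros $T_jW$ of nearly the same height. This gives (iii).
\end{proof}

\subsection{Estimates on the changes of coordinates}
Let $\gU_n=\Psi_n^{-1}\circ\Psi_{n+1}$ and $\eta_n=(y_{n+1}-y_n)/\gd_n$. By Lemma~\ref{L:compare}, for $\Im W\ge C/\ga_n$,
\begin{equation}\label{E:top}
|\gU_n(W)-\ga_nW-i\eta_n|+|\gU_n'(W)/\ga_n-1|\le Ce^{-\ga_n\Im W}.
\end{equation}

\begin{propo}\label{P:change}
There are constants $A\ge20$ and $A_1\ge A+1$ such that, for large $n$, the map $\gU_n$ is defined on $\Im W\ge A_1-1$ and takes values above height $A$. For $W=x+iy$ in this half-plane:
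\begin{itemize}
\item[(i)] $|\gU_n'(W)-\ga_n|\le Ce^{-\ga_ny/2}/y$, and $|\gU_n'(W)|\le\ga_n+0.01$;
\item[(ii)] $\Im\gU_n(W)\ge\ga_ny+cL_n(y)-C$;
\item[(iii)] $|\Re\gU_n(W)-\ga_nx|\le C$, and $\Im\gU_n(x+iy)\le\Im\gU_n(x+iy')+C$ for $y'\ge y$.
\end{itemize}
Moreover,
\begin{equation}\label{E:eta}
c\log(1/\ga_n)-C\le\eta_n\le C\log(1/\ga_n)+C .
\end{equation}
\end{propo}

\begin{proof}
Fix a large $A$. Let $t_0\ge A$ be least such that $\Psi_{n+1}(\{\Im W>t_0\})$ lies in $\Psi_n(\{\Im W>A\})$. By \eqref{E:top}, $t_0\le C/\ga_n$. The map $f^{q_n}$ plays the role of $F$ at level $n$ and the role of $G$ at level $n+1$. So for $\Im W>t_0$, \eqref{E:GF} gives
\begin{equation}\label{E:ode}
\gU_n'(W)=\pm D(\gU_n(W))(1+\epsilon),\qquad|\epsilon|\le1/10 .
\end{equation}

Let $t_0<y\le C/\ga_n$ and $z=\Psi_{n+1}(W)$. In the chart $\Psi_{n+1}$, the map $f^{q_{n-1}}$ is nearly a translation by $\pm1/\ga_n$. Hence $f^{q_{n-1}}(z)\notin\Psi_{n+1}(\D(W,cy))$. By the one-quarter theorem and \eqref{E:GF} at level $n$,
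\[cy\,|\Psi_{n+1}'(W)|\le|f^{q_{n-1}}(z)-z|\le C|\Psi_n'(\gU_n(W))| .\]
So $|\gU_n'(W)|\le C/y$. With \eqref{E:top}, this gives the first estimate of (i) for all $y>t_0$.

The curve $s\mapsto\gU_n(x+is)$, $s\ge y$, runs to $i\infty$. Along it $|D|\le C(\ga_n+1/y)$, by \eqref{E:ode}. So Lemma~\ref{L:D}(ii) gives
\begin{equation}\label{E:M}
M(\Im\gU_n(W))\le C(\ga_n+1/y).
\end{equation}
If $t_0>A$, then $\Im\gU_n$ takes values near $A$ at points with $y$ near $t_0$. Then \eqref{E:M} gives $c\le C/t_0$. So $t_0$ is bounded, and we can fix $A_1>t_0+1$ for which (i) holds in full.

By \eqref{E:M} and Lemma~\ref{L:D}(i), $\Im\gU_n(W)\ge cL_n(y)-C$. This is (ii) for $y\le\max\{A_1,1/\ga_n\}$. For larger $y$, apply the minimum principle to the bounded harmonic function $\Im\gU_n(W)-\ga_n\Im W$. Letting $y\to\infty$ gives the lower bound in \eqref{E:eta}.

Apply Proposition~\ref{P:bounds}(ii) at level $n+1$, and move up to a point $W$ of height $A_1$. A critical point then lies within $C|\Psi_n'(\gU_n(W))|$ of $\Psi_n(\gU_n(W))$. There is no critical point in $\Psi_n(\{\Im W>3\})$, so $\Im\gU_n(W)\le C$ by the one-quarter theorem. Integrating (i) upwards from $W$ gives the upper bound in \eqref{E:eta}.

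It remains to prove (iii). Let $\gamma(s)=\gU_n(x+is)$. By \eqref{E:top} it suffices to consider $s\le C/\ga_n$, and to prove there the second claim and a bound on the oscillation of $\Re\gamma$. For such $s$, \eqref{E:ode} and \eqref{E:M} give $|\gamma'(s)|\le2M(\Im\gamma(s))$ and $s\le C/M(\Im\gamma(s))$. Hence:
\begin{itemize}
\item[($*$)] if $\Im\gamma(s_1)\le\tau'$, then the part of $\gamma$ before time $s_1$ which lies above height $\tau$ has length at most $CM(\tau)/M(\tau')$.
\end{itemize}
Taking $\tau=\tau'=\Im\gamma(s_1)$ proves the second claim, with some constant $C_2$.

Let $A'$ be a large constant. By Lemma~\ref{L:D}(iii), we can cut $[A,\infty]$ into boundedly many intervals $[\tau,\tau']$ of two kinds. Those of the first kind have bounded length. Those of the second kind are at distance at least $2A'+C_2$ from $0$ and from the heights of the zeros of $D$. Cut $\gamma$ at the last time its height is at most $\tau$, for each end point $\tau$. The piece belonging to $[\tau,\tau']$ lies between the heights $\tau$ and $\tau'+C_2$. By ($*$), its length is bounded if $M(\tau)\le CM(\tau')$. This disposes of the first kind.

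For the second kind, Lemma~\ref{L:D}(ii) and \eqref{E:Dinv} with $j=q_{n-1}$ give
\[\log D(W+1)-\log D(W)=2\pi ik+O(e^{-\Im W})\]
for a bounded integer $k$. Put $E(W)=\log D(W)-2\pi ikW$. Since $E'$ is bounded, $E$ differs by a bounded amount from $\int_0^1E(W+u)\,du$. This integral has derivative $O(e^{-\Im W})$. So $E$ has oscillation at most $C$, independently of $A'$, on the $A'$-neighbourhood of any vertical segment between the heights $\tau$ and $\tau'+C_2$.

If $k=0$, then $M(\tau)\le CM(\tau')$ and we are done. If $k\ne0$, then $|E'|\le1/10$ on the $A'/2$-neighbourhood, for $A'$ large. The level curves of $\arg D=2\pi k\Re W+\Im E$ are then nearly vertical, and each stays within a bounded distance of a vertical line. Take the sign from \eqref{E:ode}. The curve $\gamma$ can cross a level curve on which $\pm iD>0$ only from left to right, and one on which $\pm iD<0$ only from right to left. So the piece is trapped between two such curves, within a bounded horizontal distance of its starting point.
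\end{proof}

Let $y_\infty=\lim y_n$ and $b_n=(y_\infty-y_n)/\gd_n$. Summing \eqref{E:eta} gives
\begin{equation}\label{E:b}
cB_n-C\le b_n\le CB_n+C .
\end{equation}

\begin{cor}\label{C:brjuno}
$\Delta(f)\ne\emptyset$ if and only if $\ga$ is a Brjuno number. In that case the linearising map of $\Delta(f)$ is an $n$-chart with base $y_\infty$, for every $n$.
\end{cor}

\begin{proof}
The linearising map of a Siegel disk is an $n$-chart for every $n$, so its base is at least $y_\infty$. Conversely, if $y_\infty<\infty$, a subsequence of $\Phi_n$ converges on $\Im w>y_\infty$ to a linearising map. Now use \eqref{E:b}.
\end{proof}

\section{Fences around the deeper charts}\label{S:fences}

Define the closed Jordan domains
\[V_n=\Psi_n(\{\Im W\ge A_1\})\cup\{0\}.\]
By Proposition~\ref{P:bounds}(ii) and Lemma~\ref{L:small}, $V_n$ comes within $o(1)$ of a critical point, so it is not small. Nor is $\partial V_n$, which separates $V_n$ from $\infty$ and $z_\infty$.

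\subsection{Separation}
Let $O_n=\{0,\infty\}\cup\{f^j(\Psi_n(5i)):0\le j<q_n\}$, and let $\rho_n$ be the hyperbolic metric of $\hat\C\setminus O_n$.

\begin{lem}\label{L:rho}
\begin{itemize}
\item[(i)] $\Psi_n^*\rho_n\asymp|dW|/\Im W$ for $10\le\Im W\le1/\gd_n$.
\item[(ii)] Fix $K$, and let $10\le\Im W\le A_1+1$. The $\rho_n$-ball of radius $K$ about $\Psi_n(W)$ is small, and lies in $\D(\Psi_n(W),C(K)|\Psi_n'(W)|)$.
\end{itemize}
\end{lem}

\begin{proof}
The upper bound in (i) is the Schwarz lemma on $\Im W>6$. For the lower bound, let $z=\Psi_n(W)$ and $r=|\Psi_n'(W)|\Im W$. The curve $\Psi_n(\{\Im W=5\})$ meets $\D(z,Cr)$ and has diameter at least $cr$. So it has a subarc of diameter at least $cr$ in $\D(z,2Cr)$.

Let $\zeta=\Psi_n(W')$ be on this subarc, and put $r'=|\Psi_n'(W')|$. Then $r'\le C|\zeta-z|\le Cr$. Also, within $Cr'$ of $\zeta$ there are two points of $O_n$ at mutual distance $\asymp r'$. Either $r'\asymp r$ for some $\zeta$, or points of $O_n$ lie very near both ends of the subarc. In both cases there are $a,b\in O_n\cap\D(z,Cr)$ with $|a-b|\ge cr$. Comparison with $\C\setminus\{a,b\}$ gives $\rho_n(z)\ge c/r$.

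The same comparison gives the inclusion in (ii). Comparison with $\C\setminus\{0,a\}$, for a point $a\in O_n$ at bounded distance from $W$ in the chart, shows that $|z|\ge c(K)|\Psi_n(W)|$ on the ball. So the ball is small by Lemma~\ref{L:small}.
\end{proof}

Let $K\ge1$. We say that a continuum $\beta$ is \textbf{$K$-tame at $W$}, at level $n$, if $\Psi_n(W)\in\beta$, $A\le\Im W\le A_1+1$, and $f^j(\beta)$ has $\rho_n$-diameter at most $K$ for $0\le j<q_n$. Such a continuum is small.

\begin{lem}\label{L:sep}
There is $C_0$, independent of $K$, such that the following hold for $n\ge n_0(K)$.
\begin{itemize}
\item[(i)] If $\beta$ is $K$-tame at $W$, then its hull meets $\Psi_n(\{\Im W'\ge A\})\cup\{0\}$ only at points $\Psi_n(W')$ with $|W'-W|\le e^{C_0K}$.
\item[(ii)] If $\beta$ and $\beta'$ are $K$-tame at $W$ and $W'$, and their hulls meet, then $|W-W'|\le e^{2C_0K}$.
\end{itemize}
\end{lem}

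\begin{proof}
By Lemma~\ref{L:rho}(i), there is $t^*=e^{CK}$ such that no $f^j(\beta)$, $j<q_n$, meets the disk $V^*=\Psi_n(\{\Im W\ge t^*\})\cup\{0\}$. Let $\Psi_n(W')\in\beta$ with $\Im W'\ge A$. By symmetry we may assume that $p=\Re(W'-W)$ lies in $[0,1/(2\gd_n)]$.

Let $\beta_j$ be the union of $f^j(\beta)$ with the images of the vertical segments from $T_jW$ and $T_jW'$ up to height $t^*$. It is a continuum of $\rho_n$-diameter at most $CK$, and it joins two points of $\partial V^*$ outside the interior of $V^*$. If $j\ga/\gd_n\in[1,p-1]$ modulo the period, these two points are linked with those of $\beta_0$. Then $\beta_j$ meets $\beta_0$.

So at least $p/2-2$ of the points $\Psi_n(T_jW)$ lie within $\rho_n$-distance $CK$ of $\Psi_n(W)$. By Lemma~\ref{L:rho}(i) they have disjoint neighbourhoods of area at least $c$ and bounded diameter. A hyperbolic ball of radius $CK$ has area at most $e^{C'K}$. Hence $p\le e^{C''K}$, and (i) holds for $\beta$ itself.

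Remove the image of the disk $|W'-W|\le e^{C_0K}$ from $\Psi_n(\{\Im W'\ge A\})\cup\{0\}$. What remains is connected, is not small, and avoids $\beta$. So it avoids the hull of $\beta$. This proves (i).

For (ii), apply (i) to $\beta\cup\beta'$ if the two continua meet. Otherwise apply it to the one whose hull contains the other.
\end{proof}

\subsection{Area and length}
Let $\sigma_n$ be the hyperbolic metric of the complement of
\[P_n=\bigcup_{0\le j\le2q_n}f^{-j}(O_n\cup O_{n-1}).\]
By the Schwarz lemma,
\begin{equation}\label{E:sigma}
(f^j)^*\rho_n\le\sigma_n\quad\text{and}\quad(f^j)^*\rho_{n-1}\le\sigma_n,\qquad0\le j\le2q_n .
\end{equation}

\begin{lem}\label{L:area}
Let $N$ be open. Suppose that each $f^j$, $2q_k\le j\le4q_k$, is at most $a$-to-one on $N$, and that no point lies in more than $a$ of the sets $f^j(N)$ for these $j$. Then $N$ has $\sigma_k$-area at most $Ca^2$.
\end{lem}

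\begin{proof}
Let $E$ be the union of the first $4q_k$ images of $O_k$, $O_{k-1}$ and the critical points, together with these sets. It consists of boundedly many orbit segments, so $|E|\le Cq_k$. The hyperbolic metric $\rho$ of $\hat\C\setminus E$ therefore has area at most $Cq_k$.

For $2q_k\le j\le4q_k$, the map $f^j$ is a covering over $\hat\C\setminus E$, and $P_k\subset f^{-j}(E)$. Hence $\sigma_k\le(f^j)^*\rho$, and the $\sigma_k$-area of $N$ is at most $a$ times the $\rho$-area of $f^j(N)$. Now average over $j$.
\end{proof}

A \textbf{fence of level $n$ and size $K$} is a continuum which meets $\partial V_n$ and has $\sigma_n$-length at most $K$. Here length means one-dimensional Hausdorff measure. By \eqref{E:sigma}, a fence is $K$-tame.

\begin{propo}\label{P:fence}
There are $K$ and $k_0$ such that, for all $m_0\ge k\ge k_0$, every point of $V_{m_0}\setminus V_k$ lies in the hull of a fence of level $k$ and size $K$.
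\end{propo}

\begin{proof}
In this proof the constants $C$ do not depend on $K$. We choose $K$ large, and then $k_0$ large in terms of $K$. Fix $m_0$ and use downward induction on $k$. The case $k=m_0$ is empty.

Let $z\in V_{m_0}\setminus V_k$. Put $\lambda=e^{2C_0(K+1)}+10$, and let $m>k$ be least with $\gd_m\le\gd_k/\lambda$. Then $q_m\ge4q_k$.

\emph{Step 1: joining $z$ to $V_k$.}
We use at most three pieces. Suppose first that $m\le m_0$. If $z\notin V_m$, the first piece is a fence $\Gamma$ of level $m$ and size $K$ whose hull contains $z$, and we pass to a point of $\Gamma\cap\partial V_m$. In any case we are now in $V_m$. If we are not in $V_{m-1}$, then by Proposition~\ref{P:change}(ii) a vertical segment of bounded length in the chart $\Psi_m$ leads into $V_{m-1}$. This is the second piece. If $m>m_0$, both pieces are omitted.

We are now in $V_l$, where $l=\min\{m-1,m_0\}$, and $\gd_k/\gd_l<\lambda$. By Lemma~\ref{L:compare}, applied to the $k$-charts $\Phi_k$ and $\Phi_l$, the part of the chart $\Psi_l$ above height $C\gd_k/\gd_l$ lies in $V_k$. If we are below that height, the third piece is the vertical segment up to it. Its hyperbolic length in the half-plane is at most $\log(C\lambda)\le CK$.

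For each piece, let $u$ be the distance to it, and let $N=\{u<1/10\}$. For $\Gamma$ we measure distance in $\sigma_m$. For a segment we use the hyperbolic metric of the half-plane. In the metric used, $N$ has area at most $CK$, because a continuum of length at most $CK$ is covered by $CK$ unit balls. Each $N$ is small, by Lemmas~\ref{L:small} and~\ref{L:rho}(ii).

\emph{Step 2: each $N$ has bounded $\sigma_k$-area.}
For a segment, $N$ has width $O(\gd_k)$ in the variable $w$ of its chart. By \eqref{E:T}, the maps $f^j$, $j\le4q_k$, are injective on $N$, and their images have bounded overlap. So Lemma~\ref{L:area} applies.

For $\Gamma$, let $\Psi_m(W)\in\Gamma\cap\partial V_m$. By \eqref{E:sigma}, for $j\le4q_k$ the continuum $f^j(\overline N)$ is $(K+1)$-tame at $T_jW$, at level $m$. If $0<|j-j'|<q_k$, then $|T_jW-T_{j'}W|\ge\gd_k/\gd_m-1\ge\lambda-1$. By Lemma~\ref{L:sep}(ii), the hulls of $f^j(\overline N)$ and $f^{j'}(\overline N)$ are then disjoint. So no point lies in more than five of these hulls.

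If the hull of $f^{j+1}(\overline N)$ contains no critical value of $f$, it has a simply connected neighbourhood without critical values. Then $f$ is injective on the connected set $f^j(N)$. This fails for at most $5(2d-2)$ values of $j$. Hence every $f^j$, $j\le4q_k$, is at most $d^{10d}$-to-one on $N$, and Lemma~\ref{L:area} applies again.

\emph{Step 3: the new fence.}
By the coarea formula and the Cauchy--Schwarz inequality, for each piece there is $r<1/10$ such that $\{u=r\}$ has $\sigma_k$-length at most $C\sqrt K$. The union of the sets $\{u\le r\}$ over the pieces is a small continuum. The boundary $\Gamma'$ of its hull is a continuum contained in the union of the three level sets. So its $\sigma_k$-length is at most $3C\sqrt K$, which is at most $K$ if $K$ is large.

The hull of $\Gamma'$ contains $z\notin V_k$ and a point of $V_k$, so it meets $\partial V_k$. It does not contain $\partial V_k$, which is not small. Hence $\Gamma'$ meets $\partial V_k$.
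\end{proof}

From now on $K$ is fixed, and constants may depend on it.

\section{Uniformisation of the attractor}\label{S:top}

Let
\[H=\bigcap_m\overline{\bigcup_{n\ge m}V_n},\qquad\gL=H\setminus\Delta(f).\]
The set $H$ is compact, and $f(H)\subset H$ by \eqref{E:T} and Lemma~\ref{L:small}. It contains $0$, and it contains $\Delta(f)$ by Lemma~\ref{L:compare}. By Proposition~\ref{P:bounds}(ii), it contains a critical point $c_f$.

\subsection{Coordinates}
We call $W$ an \textbf{$n$-coordinate} of $z$ in either of the following cases:
\begin{itemize}
\item $\Im W\ge A_1$ and $z=\Psi_n(W)$;
\item $\Im W=A_1$, and $z$ lies in the hull of a continuum $\beta\ni\Psi_n(W)$ such that $f^j(\beta)$ has diameter at most $K$ in both $\rho_n$ and $\rho_{n-1}$, for $0\le j\le2q_n$.
\end{itemize}

\begin{lem}\label{L:coord}
The following hold for large $n$, for non-zero points of $H$ and of the sets $V_m$, $m>n$.
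\begin{itemize}
\item[(i)] Each such point $z$ has an $n$-coordinate $W_n(z)$, unique up to $O(1)$. The spherical distance from $z$ to $\Psi_n(W_n(z))$ is $o(1)$.
\item[(ii)] If $z_i\to z\ne0$, then the $n$-coordinates of $z_i$ are bounded, and accumulate only at $n$-coordinates of $z$. If $z_i\to0$, their heights tend to infinity.
\item[(iii)] $W_n(z)=\gU_n(W_{n+1}(z))+O(1)$.
\item[(iv)] For $z\in H$ and $0\le j\le q_n$, $W_n(f^j(z))=W_n(z)+j\ga/\gd_n+O(1)$.
\end{itemize}
\end{lem}

\begin{proof}
Points of $V_m$ have coordinates by Proposition~\ref{P:fence} and \eqref{E:sigma}. The second condition in the definition passes to Hausdorff limits of $\beta$, and by Lemma~\ref{L:sep}(i) the hull of $\beta$ avoids a neighbourhood of $0$. This gives (ii), and existence on $H$. The rest of (i) follows from Lemmas~\ref{L:rho}(ii) and~\ref{L:sep}. For (iv), use \eqref{E:T} and Lemma~\ref{L:sep}. In the second case of the definition, $f^j(z)$ lies in the hull of $f^j(\beta)$, which is tame at $T_jW$.

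For (iii), let $W=W_{n+1}(z)$. If $z=\Psi_{n+1}(W)$, then $z=\Psi_n(\gU_n(W))$, and Lemma~\ref{L:sep}(i) gives the claim. Otherwise $z$ lies in the hull of some $\beta$. By Lemma~\ref{L:rho}(ii) and Proposition~\ref{P:change}(i), $\beta$ lies within $C|\Psi_n'(\gU_n(W))|$ of $\Psi_n(\gU_n(W))$.

If $\Im\gU_n(W)$ exceeds a suitable constant, the hull of $\beta$ therefore lies in $\Psi_n(\D(\gU_n(W),C))\subset V_n$, and we are done. If not, add to $\beta$ the image of the vertical segment from $\gU_n(W)$ to height $A_1$. The result is $C$-tame at level $n$, and Lemma~\ref{L:sep} applies.
\end{proof}

By (i), (iv) and Lemma~\ref{L:small},
\begin{equation}\label{E:rigid}
f^{q_n}\to\mathrm{id}\quad\text{uniformly on }H .
\end{equation}
Hence $f$ is injective on $H$, every point of $H$ is recurrent, and $f(X)=X$ for every closed $X\subset H$ with $f(X)\subset X$. In particular $\gL$ is closed and invariant, and $\infty\notin H$.

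By Lemma~\ref{L:coord}(iii) and Proposition~\ref{P:change}(iii), the numbers $\gd_n\Re W_n(z)\in\mathbb R/\mathbb Z$ change by $O(\gd_n)$ from level $n$ to level $n+1$. For $z\in H\setminus\{0\}$ they converge to an \textbf{angle} $x(z)$, and
\begin{equation}\label{E:angle}
\gd_n\Re W_n(z)=x(z)+O(\gd_n).
\end{equation}
By Lemma~\ref{L:coord}, $x$ is continuous and $x(f(z))=x(z)+\ga$. Put $t_n(z)=\Im W_n(z)$.

\subsection{The hairs}
Let $H_x$ consist of $0$ and the points of $H$ with angle $x$. Fix a Whitney map $\mu$ \cite{Nad}. This is a continuous function on the non-empty compact subsets of $\hat\C$ which vanishes on points and is strictly increasing under inclusion.

\begin{propo}\label{P:fan}
Each $H_x$ is either $\{0\}$ or an arc ending at $0$. Order it by $\prec$, with $0$ largest. Then $z\prec z'\ne0$ if and only if $t_n(z')-t_n(z)\to+\infty$. Let $[z,0]$ be the subarc from $z$ to $0$. The map
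\[\Theta(z)=\mu([z,0])\,e^{2\pi ix(z)},\qquad\Theta(0)=0,\]
is a homeomorphism from $H$ onto a set which is star-like about $0$.
\end{propo}

\begin{proof}
Let $z\ne z'$ be non-zero points of $H_x$, and put $d_n=t_n(z')-t_n(z)$. By Lemma~\ref{L:coord}(iii) and \eqref{E:angle}, both points satisfy
\begin{equation}\label{E:t}
t_n=\Im\gU_n(x/\gd_{n+1}+it_{n+1})+O(1).
\end{equation}
Proposition~\ref{P:change}(i) gives $|d_n|\le(\ga_n+0.01)|d_{n+1}|+C$. By Proposition~\ref{P:change}(iii), $d_{n+1}$ has the sign of $d_n$ once $|d_n|$ exceeds a constant. With \eqref{E:contr}, it follows that there is $C_3$ such that $d_n>C_3$ for one large $n$ implies $d_m\to+\infty$. The sequence $d_n$ is unbounded, since otherwise $z=z'$ by Lemmas~\ref{L:coord}(i) and~\ref{L:small}. So $d_n\to+\infty$ or $d_n\to-\infty$.

This defines a total order $\prec$ on $H_x$, with $0$ largest. By Lemma~\ref{L:coord}(ii) and the criterion $d_n>C_3$, the relation $\prec$ is open among pairs of points lying in a common $H_x$.

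Next, $H_x$ is connected. Let $z\in H_x\setminus\{0\}$ be the limit of points $z_i\in V_{m_i}$, $m_i\to\infty$. The vertical rays from $z_i$ to $0$ in the charts $\Psi_{m_i}$ subconverge to a continuum in $H$ containing $z$ and $0$. On the $i$th ray, $\gd_n\Re W_n$ is constant up to $O(\gd_n)$, for each $n\le m_i$. By Lemma~\ref{L:coord}(ii), the limit lies in $H_x$. A metric continuum with an open total order is an arc or a point.

Let $z_i\to z\ne0$. Any Hausdorff limit of $[z_i,0]$ is a continuum in $H_{x(z)}$ containing $z$ and $0$. It has no point preceding $z$, because $\prec$ is open. So it equals $[z,0]$. Openness also shows that $[z_i,0]\to\{0\}$ if $z_i\to0$. Hence $\Theta$ is continuous, and it is clearly injective with star-like image.
\end{proof}

\subsection{The boundary of the Siegel disk}
Let $\ga$ be a Brjuno number. Compare $\Phi_n$ with the linearising map, using Lemma~\ref{L:compare} and Corollary~\ref{C:brjuno}. This shows that $x$ is the linearising angle on $\Delta(f)$, and that
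\begin{equation}\label{E:inout}
t_n(z)\le b_n+C\quad\text{for }z\in\gL,\qquad t_n(\zeta)-b_n\to+\infty\quad\text{for }\zeta\in\Delta(f)\setminus\{0\}.
\end{equation}
So $H_x\cap\Delta(f)$ is a half-open terminal subarc of $H_x$. Its missing end point $z_x$ lies on $\partial\Delta(f)$.

\begin{propo}\label{P:siegel}
If $\ga$ is a Brjuno number, then $\partial\Delta(f)=\{z_x:x\in\mathbb R/\mathbb Z\}$ is a Jordan curve. If $\ga$ is a Herman number, then $\gL=\partial\Delta(f)$. Otherwise $\overline{\Delta(f)}$ contains no critical point.
\end{propo}

\begin{proof}
By \eqref{E:t} and Proposition~\ref{P:change}(ii), the heights of any non-zero point of $H$ satisfy
\begin{equation}\label{E:low}
t_n\ge\ga_nt_{n+1}+cL_n(t_{n+1})-C .
\end{equation}
Suppose that $z\prec z'$ are points of $\gL$ in the same $H_x$. Then $d_n=t_n(z')-t_n(z)\to\infty$, and $d_n\le b_n+C$. Integrating Proposition~\ref{P:change}(i) gives, for large $n$,
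\begin{equation}\label{E:up}
\begin{aligned}
d_n&\le\ga_nd_{n+1}+C\big(L_n(t_{n+1}(z'))-L_n(t_{n+1}(z))\big)+C\\
&\le\ga_nd_{n+1}+CL_n(d_{n+1})+C .
\end{aligned}
\end{equation}

Suppose that $z\in\partial\Delta(f)$. For $\zeta\in\Delta(f)\setminus\{0\}$, apply Lemma~\ref{L:rec} to the sequences $d_i$ and $t_i(\zeta)$, with $m$ large. By \eqref{E:inout}, \eqref{E:low} and \eqref{E:up}, it gives $d_n\le Ct_n(\zeta)$ with $C$ independent of $\zeta$. Letting $\zeta\to z$, we get $t_n(z')\le Ct_n(z)$. The first line of \eqref{E:up} now reads $d_n\le\ga_nd_{n+1}+C$. Since $\gd_md_m\le\gd_m(b_m+C)\to0$, the $d_n$ are bounded, a contradiction. So $\partial\Delta(f)$ meets $H_x$ only at $z_x$. The angle is then a continuous bijection from $\partial\Delta(f)$ to $\mathbb R/\mathbb Z$, and $\partial\Delta(f)$ is a Jordan curve.

Let $\ga$ be a Herman number, and let $z\prec z'$ be as above. For large $n$ put $t_i=h_{i-1}\circ\dots\circ h_n(0)$, and choose $m$ with $t_m\ge B_m$. By \eqref{E:h}, \eqref{E:b} and \eqref{E:up}, Lemma~\ref{L:rec} applies to $d_i$ and $t_i$. It gives $d_n\le C$, again a contradiction. So $\gL\cap H_x=\{z_x\}$ for all $x$.

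Let $\ga$ not be a Herman number. There is $n_1$ such that $s_m=h_{m-1}\circ\dots\circ h_{n_1}(0)<B_m$ for all $m\ge n_1$. Also $s_m\ge m-n_1$. By \eqref{E:h}, \eqref{E:b}, \eqref{E:inout} and \eqref{E:low}, Lemma~\ref{L:rec} applies to $s_i$ and $t_i(\zeta)$, for $\zeta\in\Delta(f)\setminus\{0\}$. So $t_n(\zeta)\ge c(n-n_1)$, uniformly in $\zeta$. Hence $\overline{\Delta(f)}\subset V_n$ for large $n$, and $V_n$ contains no critical point.
\end{proof}

\subsection{Orbit closures}

\begin{lem}\label{L:orbit}
Let $z_0,z\in\gL\setminus\{0\}$. If $t_n(z)\ge t_n(z_0)$ for infinitely many $n$, then $z\in\gL(z_0)$.
\end{lem}

\begin{proof}
Let $\ell_m=\Psi_m(\{\Im W=t_m(z_0)\})$. By Lemma~\ref{L:coord}(i) and (iv), every point of $\ell_m$ is within $o(1)$ of the orbit of $z_0$. So a subsequence of $\ell_m$ converges to a continuum $Y\subset\gL(z_0)$ containing $z_0$.

Fix $n$ with $t_n(z)\ge t_n(z_0)$. The curve $\ell_m$ bounds a domain of conformal radius at most $e^{-2\pi y_m}$ about $0$. Hence it meets $\Psi_n(\{\Im W>t\})$ whenever $0<t<(y_m-y_n)/\gd_n$. So $Y$ contains $0$ if $b_n=\infty$, and otherwise it contains a point with $t_n\ge b_n-C$.

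We have $t_n(z)\le b_n+C$, and $t_n$ has locally bounded oscillation by Lemma~\ref{L:coord}. As $Y$ is connected, it contains a point with $t_n=t_n(z)+O(1)$. By Lemma~\ref{L:coord}(iv), some iterate of this point has $n$-coordinate $W_n(z)+O(1)$. So $z$ is within $o(1)$ of $\gL(z_0)$. Let $n\to\infty$.
\end{proof}

\subsection{The embedding in the plane}
We use a theorem of Aarts and Oversteegen \cite[Theorems 3.2, 3.11 and 4.1]{AO}, in the form stated in \cite[Section 2]{BJR}: \emph{every homeomorphism between two one-sided hairy arcs in the plane extends to a homeomorphism of the plane.} A hairy arc is a homeomorphic copy of the part of a straight hairy circle over an interval whose end points carry no hair. It is one-sided if all its hairs are attached on the same side of the base.

\begin{lem}\label{L:embed}
Let $\Theta$ be a homeomorphism from $X\subset\C$ onto a straight hairy circle. Suppose that $X$ lies in the closed exterior $E\subset\hat\C$ of the Jordan curve $\Theta^{-1}(\partial\D)$. Then $\Theta$ extends to a homeomorphism from $E$ onto $\hat\C\setminus\D$ which fixes $\infty$.
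\end{lem}

\begin{proof}
Apply the theorem to a hairy arc in $X$, and pull back a short radial segment. This shows that some base point $p$ without a hair is the end of an arc in $E\setminus X$. The complement of $X$ has two components, as is true for $\Theta(X)$. So the arc can be prolonged to $\infty$ in $E\setminus X$.

Cut $E$ along this arc, and cut $\hat\C\setminus\D$ along the ray from $\Theta(p)$. We get two closed disks, each containing a one-sided hairy arc with its base on the boundary. Draw the second disk as a rectangle $E'$ with vertical hairs. By the theorem, $\Theta$ extends to a homeomorphism from the first disk onto a closed Jordan domain $E''$ containing the straight hairy arc.

The length of the hairs is upper semicontinuous. So there is a continuous function, zero at the two ends of the base and elsewhere larger than this length, whose subgraph lies in $E'\cap E''$ and meets their boundaries only along the base. Keep the extension on the preimage of this subgraph. What remains of each disk is a Jordan domain. Extend over it by the Schoenflies theorem, with boundary values which match on the two banks of the cut.
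\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{T:A}, \ref{T:B} and \ref{T:C}]
Let $X\subset\gL$ be non-empty, closed and invariant. By Lemma~\ref{L:orbit} and Proposition~\ref{P:fan}, $X$ contains $[z,0]\cap\gL$ for each $z\in X$. Angles of orbits are dense. Hence $X$ contains the set $X_0$, defined as $\partial\Delta(f)$ in the Brjuno case and as $\{0\}$ otherwise. Of any two non-zero points of $\gL$, one lies in the orbit closure of the other, again by Lemma~\ref{L:orbit}. So the sets $X$ are totally ordered by inclusion.

The critical point $c_f$ lies in no $V_n$, so $t_n(c_f)=A_1$ for all $n$. By Lemma~\ref{L:orbit}, $\gL(c_f)=\gL$. Proposition~\ref{P:siegel} now gives Theorem~\ref{T:A}(i). It also shows that $\gL\ne X_0$ when $\ga$ is not a Herman number.

The point $c_f$ is recurrent, and it is not periodic, since its angle rotates. A recurrent critical point in the Fatou set is periodic. So $\gL$ lies in the Julia set. By Montel's theorem, the interior of the invariant set $H\ne\hat\C$ lies in the Fatou set. Hence $\gL$ has empty interior.

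\emph{Topology.}
Let $\ga$ not be a Herman number, and let $X\ne X_0$. Rescale $\Theta$ along rays, so that in the Brjuno case it maps $\partial\Delta(f)$ to the unit circle. Then $\Theta(X)$ has one of the two forms in Section~\ref{SS:hairy}, with an upper semicontinuous function $R$.

By \eqref{E:rigid}, the tip of each hair of $X$ is the limit of its images under $f^{q_n}$. Their angles approach its angle from alternate sides. This gives (b). The set $\{R>0\}$ is non-empty and invariant under rotation by $\ga$, so it is dense. If it contained an interval, then by Baire's theorem $R$ would be bounded below on a smaller one. By invariance of domain, $\gL$ would then have interior. This gives (a).

In the Brjuno case, Lemma~\ref{L:embed} and the Schoenflies theorem extend $\Theta|_X$ to the plane. In the other case, $\arg z-2\pi x(z)\to0$ as $z\to0$ in $H$, by \eqref{E:angle} and the normalisation of the charts. Apply the map $z\mapsto z+z/|z|$ to $X\setminus\{0\}$ and to its image under $\Theta$. Then $\Theta$ induces a homeomorphism between the closures, which is the identity on the unit circle. Extend it by Lemma~\ref{L:embed} and collapse the circle. Thus $X$ is a one-sided hairy Jordan curve in the first case, and a Cantor bouquet in the second. Taking $X=\gL$ completes the proof of Theorem~\ref{T:A}.

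\emph{The arc of invariant sets.}
The sets $X$ form a compact chain in the Hausdorff metric, on which $X\mapsto\mu(X\cup\Delta(f))$ is continuous and injective. We show that it takes every value $s$ strictly between its extremes.

Any subsequential limit of $V_m$ is an invariant subset of $H$ containing $\Delta(f)$ and a critical point. The argument for $c_f$ applies to that critical point, so the limit is $H$. Hence for large $m$ there is $t\ge A_1$ such that $Y_m=\Psi_m(\{\Im W\ge t\})\cup\{0\}$ has $\mu(Y_m)=s$. A subsequential limit $Y$ of $Y_m$ is an invariant continuum in $H$, with $0\in Y$ and $\mu(Y)=s$. It meets $\gL\setminus X_0$, so it contains $X_0$. Being connected and invariant, it contains $\Delta(f)$. So $X=Y\cap\gL$ has the required value. This proves Theorem~\ref{T:B}.

\emph{Dense orbits.}
Suppose that $X$ is not an orbit closure. Since orbit closures form a chain, $X$ is then a countable union of proper closed invariant subsets. By Baire's theorem one of them, $X'$, has interior in $X$. For $z\in X\setminus X'$ we have $\gL(z)\supset X'$, so the orbit of $z$ enters $X'$. As $z$ is recurrent, $z\in X'$, a contradiction. With \eqref{E:rigid}, this proves Theorem~\ref{T:C}.
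\end{proof}

\begin{proof}[Proof of Corollary \ref{T:D}]
Combine Corollary~\ref{C:brjuno} with Proposition~\ref{P:siegel}. In the Herman case, $c_f\in\gL=\partial\Delta(f)$.
\end{proof}

\begin{thebibliography}{RRRS11}
\bibitem[AO93]{AO} J. Aarts and L. Oversteegen, \emph{The geometry of Julia sets}, Trans. Amer. Math. Soc. 338 (1993), 897--918.
\bibitem[BJR12]{BJR} K. Bara\'nski, X. Jarque and L. Rempe, \emph{Brushing the hairs of transcendental entire functions}, arXiv:1101.4209.
\bibitem[BS01]{BS} I. Benjamini and O. Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. 6 (2001).
\bibitem[Brj71]{Brj} A. D. Brjuno, \emph{Analytic form of differential equations}, Trudy Moskov. Mat. Ob\v s\v c. 25 (1971).
\bibitem[BCR26]{BCR} X. Buff, A. Ch\'eritat and P. Roesch, \emph{Biggest bounded type Siegel disks of monic polynomials include those that stick to all critical points}, arXiv:2606.24833.
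\bibitem[Che17]{C17} D. Cheraghi, \emph{Topology of irrationally indifferent attractors}, arXiv:1706.02678.
\bibitem[Che23]{C23} D. Cheraghi, \emph{Arithmetic geometric model for the renormalisation of irrationally indifferent attractors}, arXiv:2112.14557.
\bibitem[Ch\'e11]{Ch} A. Ch\'eritat, \emph{Relatively compact Siegel disks with non-locally connected boundaries}, Math. Ann. 349 (2011).
\bibitem[Dou87]{Dou} A. Douady, \emph{Disques de Siegel et anneaux de Herman}, Ast\'erisque 152--153 (1987), 151--172.
\bibitem[DLL26]{DLL} D. Dudko, W. R. Lim and M. Lyubich, \emph{Rigidity of the attractor of neutral renormalization}, arXiv:2609.37383.
\bibitem[DLZ26]{DLZ} D. Dudko, Y. Luo and R. Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.
\bibitem[DL22]{DL} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.
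\bibitem[G\'S03]{GS} J. Graczyk and G. \'Swi\k{a}tek, \emph{Siegel disks with critical points in their boundaries}, Duke Math. J. 119 (2003).
\bibitem[Her85]{H85} M. Herman, \emph{Are there critical points on the boundaries of singular domains?}, Comm. Math. Phys. 99 (1985).
\bibitem[IS06]{IS} H. Inou and M. Shishikura, \emph{The renormalization for parabolic fixed points and their perturbation}, preprint, 2006.
\bibitem[Lim26]{Lim} W. R. Lim, \emph{Lebesgue measure of the postcritical set of neutral quadratic polynomials}, arXiv:2609.35563.
\bibitem[Ma\~n93]{Man} R. Ma\~n\'e, \emph{On a theorem of Fatou}, Bol. Soc. Brasil. Mat. 24 (1993).
\bibitem[Nad92]{Nad} S. Nadler, \emph{Continuum theory}, Marcel Dekker, 1992.
\bibitem[PM97]{PM} R. P\'erez-Marco, \emph{Fixed points and circle maps}, Acta Math. 179 (1997), 243--294.
\bibitem[PZ04]{PZ} C. L. Petersen and S. Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. 159 (2004).
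\bibitem[RRRS11]{RRRS} G. Rottenfusser, J. R\"uckert, L. Rempe and D. Schleicher, \emph{Dynamic rays of bounded-type entire functions}, Ann. of Math. 173 (2011).
\bibitem[SY18]{SY} M. Shishikura and F. Yang, \emph{The high type quadratic Siegel disks are Jordan domains}, preprint version, 2018.
\bibitem[Sie42]{Sie} C. L. Siegel, \emph{Iteration of analytic functions}, Ann. of Math. 43 (1942).
\bibitem[Yoc95]{Y95} J.-C. Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).
\bibitem[Yoc02]{Y02} J.-C. Yoccoz, \emph{Analytic linearization of circle diffeomorphisms}, Lecture Notes in Math. 1784, Springer, 2002.
\bibitem[Zha11]{Zha} G. Zhang, \emph{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math. 185 (2011).
\end{thebibliography}
\end{document}
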